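\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}

\title{Finite covers with bounded rank and\\
the congruence subgroup property for\\
unitary lattices in $\SL_n(\R)$ and $\SL_n(\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

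\begin{document}\maketitle

\begin{abstract}
We prove Serre's congruence subgroup conjecture for the cocompact lattices in $\SL_n(\R)$ and $\SL_n(\C)$, $n\ge7$, that come from unitary groups in at least three variables over a division algebra. The degree of the algebra is arbitrary; the theorems of Rapinchuk and Tomanov require degree at most two. We construct a cofinal family of normal subgroups of finite index with a bounded number of generators, and show that this family forces the congruence kernel to be finite.
\end{abstract}

\section{Introduction}

The {\it rank} $d(H)$ of a group $H$ is the least size of a generating set, taken in the topological sense if $H$ is profinite.
Let $G$ be an absolutely almost simple, simply connected group over a number field $K$, with $G(K\otimes\R)$ noncompact. Completing $G(K)$ with respect to its arithmetic subgroups and its congruence subgroups gives an exact sequence
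\[
1\longrightarrow C(G)\longrightarrow\widehat G\longrightarrow G(\mathbb A_f)\longrightarrow1,
\]
where $\mathbb A_f$ is the ring of finite adeles of $K$. The profinite group $C(G)$ is the {\it congruence kernel}.

\begin{conjecture}[Serre \cite{Se}]\label{serre}
If $G(K\otimes\R)$ has real rank at least two, then $C(G)$ is finite.
\end{conjecture}

This is known when $G$ is $K$-isotropic, that is, for non-cocompact lattices \cite{Rag}. It is also known for most anisotropic groups that are not of type $A$; see the survey \cite{PrR2}.

The outer forms of type $A_{n-1}$ are described as follows. Let $L/K$ be a quadratic extension, and let $D$ be a central division $L$-algebra of degree $r$, with an involution that induces the nontrivial automorphism of $L/K$. Let $h$ be a nondegenerate hermitian form on $V=D^m$, and put
\[
G=\SU(V,h),\qquad n=mr.
\]
The following theorem was obtained by developing a method of Kneser \cite{Kn}.

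\begin{theorem}[Rapinchuk, Tomanov; {\cite{To}, \cite[Theorem~3]{Ra1}}]
Conjecture~\ref{serre} holds for $\SU(V,h)$ if $r\le2$ and $m\ge4$.
\end{theorem}

We know of no published case of the conjecture for an anisotropic group with $r\ge3$. The recent theorem of Rapinchuk \cite{Ra2} allows all degrees, but it concerns $S$-arithmetic groups for infinite sets $S$ of positive density. Our result has no restriction on $r$.

\begin{theorem}\label{main}
Let $G=\SU(V,h)$ be $K$-anisotropic, with $m\ge3$ and $n\ge7$. Suppose that $G(K_{v_0})\cong\SL_n(k)$ at one archimedean place $v_0$, where $k=K_{v_0}$ is $\R$ or $\C$, and that $G$ is compact at the other archimedean places. Then $C(G)$ is finite.
\end{theorem}

The symmetric spaces here, $\SL_n(\R)/\mathrm{SO}(n)$ and $\SL_n(\C)/\SU(n)$, are not of Hermitian type. By the arithmeticity theorem \cite{Ma}, a lattice acting on one of them comes from a group $\SL_m(D)$ or $\SU(D^m,h)$, with $m$ dividing $n$. So for odd $n\ge7$ the conjecture holds for all these lattices except possibly those with $m=1$. Products, and factors $\SL_{n/2}(\mathbb H)$, are treated in Theorem~\ref{products}.

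\bigskip

The question of bounded rank is suggested by a construction of Fujiwara \cite{Fu}, who found covers of a product of two hyperbolic surfaces with bounded rank and arbitrarily large injectivity radius. He uses large finite quotients that are defined by a bounded number of relators. In a fibre product over such a quotient, the commuting factors turn the relators, which only generate the kernel normally, into ordinary generators. We prove a similar bound on the rank in an irreducible lattice.

\begin{theorem}\label{rank}
Let $G$ be as in Theorem~\ref{main}, and let $\Gamma<G(K)$ be arithmetic. There are elements $s_1,\ldots,s_m\in\Gamma$ of infinite order such that the normal subgroups
\[
N_j=\langle\!\langle s_1^j,\ldots,s_m^j\rangle\!\rangle_\Gamma\qquad(j\ge1)
\]
have finite index in $\Gamma$ and satisfy $\sup_j d(N_j)<\infty$.
\end{theorem}

Every subgroup of finite index contains some $N_j$. For non-cocompact lattices of higher rank, arbitrarily small finite-index subgroups of bounded rank were found by Sharma and Venkataramana \cite{SV}, using unipotent elements; see \cite{BFMV} for the question in general.

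The finite group $Q_j=\Gamma/N_j$ is obtained from $\Gamma$ by adding $m$ relators. As in \cite{Fu}, it follows that the fibre product $\Gamma\times_{Q_j}\Gamma\cong N_j\rtimes\Gamma$ has bounded rank. To bound the rank of $N_j$ itself, we use commuting factors inside the unitary group. A {\it frame} is a set of $m$ mutually orthogonal $D$-lines in $V$. Each frame gives a product $\mathrm U(x_1)\times\cdots\times\mathrm U(x_m)$. Up to scalars, we take one relator in each factor, in such a way that their product is a diagonal element and hence central. Then any $m-1$ of these relators generate the last one.

Fix a frame $\{e_1,\ldots,e_m\}$. Call its $\Gamma$-translates {\it admissible}, and let $\mathcal L$ be the set of lines that occur in them. The {\it span} of $\mathcal S\subset\mathcal L$ is the smallest subset of $\mathcal L$ that contains $\mathcal S$ and contains an admissible frame whenever it contains $m-1$ of its lines. Theorem~\ref{rank} reduces to the following statement, in which $j$ does not appear.

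\begin{lemma}[Frame lemma]\label{frame}
Under the assumptions of Theorem~\ref{rank}, the set $\mathcal L$ is the span of a finite subset.
\end{lemma}

We prove it in Section~\ref{frameproof}, using Ratner's orbit closure theorem. The last step of that proof is modelled on the horoball criterion for finite generation of Bieri and Geoghegan \cite{BG}. Relations that persist under taking powers appear in the Dicks--Leary presentations of Bestvina--Brady groups \cite{DL}.

To deduce Theorem~\ref{main}, we study the simple quotients of $C(G)$. This approach comes from Platonov and Rapinchuk \cite{PlR1} and Lubotzky \cite{Lu}, who derived the finiteness of $C(G)$ from bounded generation by cyclic subgroups and from related growth conditions. Our lattices are not boundedly generated \cite{CRRZ}, and Theorem~\ref{rank} takes the place of that hypothesis.

Such arguments usually assume the Margulis--Platonov conjecture on normal subgroups of $G(K)$. The appendix proves a weak form of it, which makes Theorem~\ref{main} unconditional.

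\section{Two counting lemmas}

The first lemma says that a subgroup of small rank detects few simple quotients. Homomorphisms and cohomology of profinite groups are continuous throughout.

\begin{lemma}[Rank and simple quotients]\label{count}
Let $E$ be a profinite group, $C'$ a closed normal subgroup, and $N$ an open normal subgroup.
\begin{enumerate}
\item Among the $E$-invariant homomorphisms $C'\to\F_p$, those that vanish on $N\cap C'$ form a subspace of codimension at most
\[
d(N)+\dim H^2(E/C',\F_p).
\]
\item Let $F$ be a nonabelian finite simple group. At most $|\Aut F|^{d(N)}$ open subgroups $R<C'$ are normal in $E$, satisfy $C'/R\cong F$, and do not contain $N\cap C'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the five-term exact sequence, the invariant homomorphisms that extend to $E$ have codimension at most $\dim H^2(E/C',\F_p)$. Their restrictions to $N\cap C'$ extend to $N$, so these restrictions form a space of dimension at most $d(N)$.

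(2) For each $R$, fix an isomorphism $C'/R\cong F$. Conjugation gives a homomorphism $N\to\Aut F$ whose kernel meets $C'$ in $N\cap R$. It suffices to show that $N\cap R$ determines $R$. If $R\ne R'$, then $C'$ maps onto $C'/R\times C'/R'$. The image of $N\cap C'$ is normal and projects nontrivially to both factors, so it is the whole product. Hence $N\cap R\ne N\cap R'$.
\end{proof}

\begin{lemma}[Orders of matrices]\label{order}
For primes $p$ and $\ell$ there is a constant $c$ such that, for all $t\ge1$, every element of $\ell$-power order in $\GL_t(\F_p)$ has order at most $ct$.
\end{lemma}

\begin{proof}
If $\ell=p$, the element is unipotent and its order is less than $pt$. If $\ell\ne p$, an element of order $\ell^b$ has an eigenvalue of order $\ell^b$. So $t$ is at least the order of $p$ modulo $\ell^b$. This is at least $\ell^b/c$, because $p$ topologically generates an open subgroup of $\mathbb Z_\ell^\times$.
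\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{rank}}\label{mainproof}

In this section we take Lemma~\ref{frame} for granted. Since $h$ is anisotropic, every $D$-line $x\subset V$ has an orthogonal projection $P_x\in\End_D(V)$.

\begin{proof}[Proof of Theorem~\ref{rank}]
The place $v_0$ splits in $L$. By Dirichlet's theorem, there is a unit $u\in\mathcal O_L^\times$ of infinite order with $N_{L/K}(u)=1$. Put
\[
s_x=u^{m-1}P_x+u^{-1}(1-P_x).
\]
This element is unitary, has reduced norm one, and has infinite order. Also $\gamma s_x\gamma^{-1}=s_{\gamma x}$ for $\gamma\in\Gamma$. Each $s_i=s_{e_i}$ preserves an $\mathcal O_L$-lattice in $V$. After replacing $u$ by a power, we may therefore assume that $s_x\in\Gamma$ for all $x\in\mathcal L$. Then
\[
N_j=\langle s_x^j:x\in\mathcal L\rangle.
\]
This is an infinite normal subgroup of an irreducible lattice of higher rank, so it has finite index by Margulis's normal subgroup theorem \cite{Ma}.

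For a frame $\{x_1,\ldots,x_m\}$, the elements $s_{x_i}$ commute and their product is $1$. Hence
\[
s_{x_1}^j\cdots s_{x_m}^j=1\qquad\text{for every }j.
\]
Let $\mathcal S$ be a finite set that spans $\mathcal L$. By this identity, the group generated by the $s_y^j$ with $y\in\mathcal S$ contains $s_x^j$ for every $x$ in the span of $\mathcal S$. Thus $d(N_j)\le|\mathcal S|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $C=C(G)$, and let $\Gamma$ be a congruence subgroup. Its closure $\widehat\Gamma$ in $\widehat G$ is its profinite completion, and is an open subgroup containing $C$. Let $\widehat N_j$ be the closure of $N_j$. Since $m\ge3$, the group $G$ is isotropic at every finite place $v$. So $G(K_v)$ is generated by unipotent elements and has no proper subgroup of finite index \cite[Chapter~7]{PlR2}.

\medskip
\noindent{\bf Claim.} {\it Let $C'$ be an open subgroup of $C$ that is normal in $\widehat G$, and let $F$ be a finite simple group. Then $C'$ has only finitely many open normal subgroups with quotient $F$.}
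\medskip

If $F$ has prime order $p$, put $Y=\Hom(C',\F_p)$. Otherwise let $Y$ be the set of subgroups in the claim, and put $p=2$. We must show that $Y$ is finite. The group $\widetilde G=\widehat G/C'$ is an extension of $G(\mathbb A_f)$ with finite kernel $C/C'$, and it acts on $Y$ with open stabilizers.

A {\it box} is an open subgroup $U<\widehat\Gamma/C'$ that maps isomorphically onto a product $\prod_wU_w<G(\mathbb A_f)$. We identify $U$ with this product, and write $U^v=\prod_{w\ne v}U_w$. Boxes form a base of neighbourhoods of the identity.

Each $U_w$ has finite cohomology groups with coefficients in $\F_p$ \cite{La}. For almost all $w$, it is an extension of $\SL_n(\F_q)$ or $\SU_n(\F_q)$ with kernel of order prime to $p$. These finite groups are perfect and have trivial Schur multiplier for large $q$ \cite{St}. So $H^1(U_w,\F_p)$ and $H^2(U_w,\F_p)$ vanish for almost all $w$, and $H^2(U,\F_p)$ is finite. The preimage $\widehat U$ of $U$ in $\widehat\Gamma$ is finitely generated. Lemma~\ref{count}, with $N=E=\widehat U$, now shows that the fixed set $Y^U$ is finite for every box $U$.

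\bigskip

Fix a place $v$ over a prime $\ell$, and a box $U$ such that $U_v$ is a uniform pro-$\ell$ group. We show that $Y^{U^v}$ is also finite. This is where the bound on the rank is used.

Let $\mathfrak u=\log U_v$, and put
\[
U_{v,i}=\exp(\ell^i\mathfrak u)=\{g^{\ell^i}:g\in U_v\}.
\]
The group $U_{v,i}$ is uniform, its Frattini subgroup is $U_{v,i+1}$, and the logarithm identifies the group $U_{v,i}/U_{v,2i}$ with $\ell^i\mathfrak u/\ell^{2i}\mathfrak u$; see \cite{DDMS}. Let $Y_i$ be the fixed set of $U^v\times U_{v,i}$. Put $t_i=\dim Y_i$ if $F$ is abelian, and $t_i=|Y_i|$ otherwise.

Choose $j$ with $\widehat N_j<\widehat U$. The logarithms at $v$ of the elements $s_x^j$, $x\in\mathcal L$, span a nonzero $\Gamma$-invariant $\mathbb Q_\ell$-subspace of $\Lie G(K_v)$. Since the closure of $\Gamma$ in $G(K_v)$ is open, this subspace is an ideal, so it is the whole Lie algebra. Hence their $\mathbb Z_\ell$-span contains $\ell^a\mathfrak u$ for some $a$.

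Let $i>a$, put $N=\widehat N_{j\ell^i}$, and let $H$ be the image of $N$ in $U_v$. Then $H<U_{v,i}$, and the image of $H$ modulo $U_{v,i+a+1}$ contains that of $U_{v,i+a}$. By the Frattini property,
\begin{equation}\label{sandwich}
U_{v,i+a}<H<U_{v,i}.
\end{equation}
Let $E$ be the preimage in $\widehat\Gamma$ of $U^v\times U_{v,i+a+1}$. By \eqref{sandwich}, the index of $N\cap E$ in $N$ is bounded independently of $i$. So $d(N\cap E)$ is bounded, by Theorem~\ref{rank} and Schreier's inequality. The dimension of $H^2(E/C',\F_p)$ is also bounded, because the Betti numbers of a uniform group depend only on its dimension and on the primes $p,\ell$ \cite{La}.

We have $[N,C']<N\cap C'$. Thus an element of $Y_{i+a+1}$ that vanishes on $N\cap C'$, or contains it in the nonabelian case, is fixed by $N$. It is also fixed by $U^v$, so it lies in $Y_{i+a}$ by \eqref{sandwich}. Applying Lemma~\ref{count} to $N\cap E$, we find that $t_{i+a+1}-t_{i+a}$ is bounded. Therefore
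\[
t_i=O(i).
\]

The group $U_v$ acts linearly on $Y_i$ in the abelian case, and on $\F_p^{Y_i}$ in the other case. By Lemma~\ref{order}, its image has exponent $\ell^b=O(i)$. So $U_{v,b}$ acts trivially on $Y_i$, which means that $Y_i\subset Y_b$. For large $i$ we have $b<i$, and hence $Y_i=Y_{i-1}$. Thus $Y^{U^v}=\bigcup_iY_i$ is finite.

\bigskip

We can now prove the claim. Let $\widetilde G_v$ be the preimage of $G(K_v)$ in $\widetilde G$. Every subgroup of finite index in $\widetilde G_v$ maps onto $G(K_v)$, so its index is at most $|C/C'|$. Hence there is a smallest such subgroup $\widetilde G_v^0$.

Let $y\in Y$, and choose a box $U$ that fixes $y$, with $U_v$ uniform. The group $\widetilde G_v$ is compactly generated, and commutes with $U^v$ modulo the finite group $C/C'$. After shrinking $U^v$, the two groups commute. The $\widetilde G_v$-orbit of $y$ then lies in the finite set $Y^{U^v}$. So $\widetilde G_v^0$ fixes $y$.

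Thus the kernel of the action of $\widetilde G$ on $Y$ contains every $\widetilde G_v^0$. This kernel is closed, so it maps onto $G(\mathbb A_f)$. It therefore has finite index, is open, and contains a box $U$. Hence $Y=Y^U$ is finite, and the claim follows.

\bigskip

Let $R$ be an open normal subgroup of $C$. Among the open subgroups of $C$ that are normal in $\widehat G$, choose one, $C'$, whose image in $C/R$ has least order. Suppose that this image has a simple quotient $F$. By the claim, the intersection of all open normal subgroups of $C'$ with quotient $F$ is open. It is normal in $\widehat G$ and has smaller image, which is a contradiction. So $C'<R$.

It follows that $C$ is an inverse limit of finite groups on which $G(K)$ acts. By Lemma~\ref{smallest}, the group $G(K)$ has a smallest subgroup $G_0$ of finite index, and $G_0$ is perfect. Its closure $\widehat G_0$ centralizes $C$. It is normal and of finite index in $\widehat G$, so it maps onto $G(\mathbb A_f)$. With $C_0=C\cap\widehat G_0$, we obtain a central extension
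\[
1\longrightarrow C_0\longrightarrow\widehat G_0\longrightarrow G(\mathbb A_f)\longrightarrow1
\]
that splits over $G_0$. Since $G_0$ is perfect and dense in $\widehat G_0$, transgression embeds the character group of $C_0$ in the measurable cohomology group $H^2(G(\mathbb A_f),\R/\mathbb Z)$. The resulting classes vanish on $G_0$, so their restrictions to $G(K)$ are killed by $[G(K):G_0]$. By \cite[Theorem~2.7]{PrR1}, the restriction map
\[
H^2(G(\mathbb A_f),\R/\mathbb Z)\longrightarrow H^2(G(K),\R/\mathbb Z)
\]
has finite kernel. So the abelian group $C_0$ has finite exponent. By the claim, $C_0/C_0^p$ is finite for every prime $p$. Hence $C_0$ is finite, and so is $C$.
\end{proof}

A proof of the full Margulis--Platonov conjecture has been announced in \cite{OAI}. If one grants it, Theorem~\ref{main} and \cite[Theorems~2 and~3]{PrR2} give $C(G)=1$ when $k=\R$.

\section{Proof of Lemma \ref{frame}}\label{frameproof}

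We first show that $\mathcal L$ is spanned by the lines on which a certain linear function of $P_x$ is small. We then interpret this in the symmetric space.

\begin{proof}
The assumptions give
\[
n\ge3r,\qquad n-2r\ge3.
\]
Let $\mathcal R=\End_D(V)$, with the adjoint involution $*$. Fix an embedding $L\to k$ over $v_0$, so that
\[
\mathcal R\subset\mathcal R\otimes_Lk=M_n(k)\subset M_n(\C).
\]
Each $P_x$ is then a point of the irreducible variety $\mathcal P$ of idempotents of rank $r$ in $M_n(\C)$. From now on, kernels and images refer to these matrices. Let $G_x=\SU(x^\perp)$, acting trivially on $x$. Then $G_x(k)=\SL(\ker P_x)$, and $\Gamma_x=\Gamma\cap G_x(K)$ is a Zariski dense lattice in this group.

Fix a matrix $\nu\in M_n(k)$ of rank $r$ with $\nu^2=0$. Put $A=\im\nu$ and $B=\ker\nu$, so that $A\subset B$. For a matrix $P$, let
\[
z(P):A\longrightarrow k^n/B
\]
be the map induced by $P$. If $P$ is an idempotent of rank $r$ and $z(P)$ is invertible, then
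\begin{equation}\label{split}
k^n=A\oplus(B\cap\ker P)\oplus\im P,\qquad B=A\oplus(B\cap\ker P).
\end{equation}
In that case let $M(P)=\SL(B\cap\ker P)$, acting trivially on the other two summands. This subgroup of $\SL(\ker P)$ acts trivially on $A$ and on $k^n/B$. Its Lie algebra has complex span
\[
\mathfrak m(P,\nu)=\{W\in\mathfrak{sl}_n(\C):WP=PW=W\nu=\nu W=0\}.
\]

\medskip
\noindent{\bf Step 1.} {\it There is a nonempty Zariski open set $\mathcal O\subset\mathcal P$ with the following property. If $P_y\in\mathcal O$, then $z(P_y)$ is invertible and $M(P_y)$ lies in no proper $K$-subgroup of $G_y$.}
\medskip

The hermitian elements of $\mathcal R$ form a $K$-structure on the vector space $M_n(\C)$. For $\tau\in\Aut(\C/K)$, let $\theta_\tau$ be the $\tau$-semilinear map that fixes them. Its restriction to $\mathcal R$ is the identity if $\tau$ fixes $L$, and is $*$ otherwise. So $\theta_\tau$ is a ring automorphism in the first case and an anti-automorphism in the second. The matrix $\nu_\tau=\theta_\tau(\nu)$ has rank $r$ and square zero, and
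\begin{equation}\label{galois}
\theta_\tau\bigl(\mathfrak m(P_y,\nu)\bigr)=\mathfrak m(P_y,\nu_\tau).
\end{equation}

Put $A_*=\bigcap_\tau\im\nu_\tau$ and $B_*=\sum_\tau\ker\nu_\tau$. We show that $A_*=0$ and $B_*=\C^n$. An anti-automorphism $\theta_\tau$ exchanges the right ideal $\bigcap\nu_\tau M_n(\C)$ with the left ideal $\bigcap M_n(\C)\nu_\tau$. So $\dim A_*=\operatorname{codim}B_*$. If this number is positive, then
\[
\bigcap_\tau\nu_\tau M_n(\C)\nu_\tau=\{W:\im W\subset A_*,\ B_*\subset\ker W\}
\]
is a nonzero space of matrices of square zero. It is stable under all $\theta_\tau$, so it contains a nonzero hermitian element $W\in\mathcal R$. Then $W^*W=0$, contrary to the anisotropy of $h$.

Choose finitely many matrices $\nu_1=\nu,\nu_2,\ldots$ among the $\nu_\tau$, whose images $A_i$ and kernels $B_i$ satisfy $\bigcap A_i=0$ and $\sum B_i=\C^n$. Let $\mathcal O$ be the set of $P\in\mathcal P$ such that, for all $i,j$,
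\begin{enumerate}
\item[(a)] $A_i\cap\ker P=0$ and $B_i\cap\im P=0$;
\item[(b)] $(B_i\cap B_j)+\ker P=\C^n$ and $(A_i+A_j)\cap\im P=0$;
\item[(c)] $B_i\cap\ker P\not\subset A_j+\im P$.
\end{enumerate}
Since $n\ge3r$, conditions (a) and (b) define nonempty open sets. Each condition in (c) is open on the set where (a) holds. To satisfy it, first choose $\im P$ complementary to all the $B_l$. Since $\dim B_i\ge2r$, there is a vector $w\in B_i$ outside $A_j+\im P$ and outside every $A_l$. Then take for $\ker P$ a generic subspace of codimension $r$ through $w$. As $\mathcal P$ is irreducible, $\mathcal O$ is open and nonempty.

Let $P\in\mathcal O$. By (a), $z(P)$ is invertible, and
\[
\ker P=S_i\oplus T_i,\qquad S_i=B_i\cap\ker P,\quad T_i=(A_i+\im P)\cap\ker P.
\]
The algebra $\mathfrak m(P,\nu_i)$ is $\mathfrak{sl}(S_i)$, acting by zero on $T_i$. We show that the Lie algebra $\mathfrak l$ generated by these algebras is $\mathfrak{sl}(\ker P)$.

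By (b), $B_i=(B_1\cap B_i)+S_i$. So $\C^n=B_1+\sum S_i$, which gives $\sum S_i=\ker P$. If $w\in\bigcap T_i$, write $w=a_i+p_i$ with $a_i\in A_i$ and $p_i\in\im P$. By (b), all the $a_i$ are equal, so they vanish, and $w\in\im P\cap\ker P=0$. Thus $\bigcap T_i=0$. Now let $S'\subset\ker P$ be a nonzero $\mathfrak l$-invariant subspace. Whenever $S'\not\subset T_i$, we have $S_i\subset S'$. This happens for some $i$, and then for all $i$ by (c). So $\mathfrak l$ is irreducible on $\ker P$.

Write $S=S_1$ and $T=T_1$. Since $\dim S\ge3$, the trivial, standard, dual and adjoint modules of $\mathfrak{sl}(S)$ are pairwise nonisomorphic. Hence
\[
\mathfrak l=\mathfrak{sl}(S)\oplus(T'\otimes S^*)\oplus(S\otimes T'')\oplus\mathfrak l_0,
\]
where $T'\subset T$, $T''\subset T^*$, and $\mathfrak l_0$ centralizes $\mathfrak{sl}(S)$. The algebra $\mathfrak l_0$ normalizes $T'\otimes S^*$, so $S\oplus T'$ is $\mathfrak l$-invariant. Thus $T'=T$, and dually $T''=T^*$. The two off-diagonal blocks generate $\mathfrak{sl}(\ker P)$, as required.

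Finally, let $P=P_y$, and suppose that a $K$-subgroup of $G_y$ contains $M(P_y)$. Its complex Lie algebra is spanned by skew-hermitian elements of $\mathcal R$, so it is stable under all $\theta_\tau$. By \eqref{galois} it contains $\mathfrak l$. So the subgroup is $G_y$.

\medskip
\noindent{\bf Step 2.} {\it If $P_y\in\mathcal O$ and $\mathcal V\subset G_y(\C)$ is nonempty and Zariski open, then $M(P_y)(\Gamma_y\cap\mathcal V)$ is dense in $G_y(k)$.}
\medskip

There is a nonzero regular function $f$ on $G_y$, defined over $K$, that vanishes at all $K$-points outside $\mathcal V$. Choose $\gamma\in\Gamma_y$ with $f(\gamma)\ne0$. Reducing modulo a suitable prime, we find a subgroup $\Lambda$ of finite index in $\Gamma_y$ with $\Lambda\gamma\subset\mathcal V$. It suffices to show that $M(P_y)\Lambda$ is dense.

The group $M(P_y)$ is generated by unipotent one-parameter subgroups. By Ratner's theorem \cite{Rat}, the closure of $M(P_y)\Lambda$ is $H\Lambda$, where $H$ is a closed connected subgroup containing $M(P_y)$ and $H\cap\Lambda$ is a lattice in $H$. By Dani's form of the Borel density theorem \cite{Da}, the Zariski closure of $H\cap\Lambda$ contains all unipotent one-parameter subgroups of $H$. This closure is defined over $K$, so it is $G_y$ by Step~1. The largest $k$-subspace of $\Lie H$ is nonzero and is normalized by $H\cap\Lambda$. It is therefore a nonzero ideal of $\Lie G_y(k)$, and $H=G_y(k)$.

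\medskip
\noindent{\bf Step 3.} {\it For every norm on $\Hom(A,k^n/B)$ and every $\varepsilon>0$, the set $\mathcal L$ is spanned by the lines $y\in\mathcal L$ such that $z(P_y)$ is invertible and $\|z(P_y)\|<\varepsilon$.}
\medskip

Call $P,P'\in\mathcal P$ {\it orthogonal} if $PP'=P'P=0$. For a nonempty Zariski open set $\mathcal U\subset\mathcal P$, let $\mathcal U^+$ be the set of idempotents in $\mathcal P$ that are orthogonal to some member of $\mathcal U$. It is nonempty and open, because the orthogonal pairs form a single $\GL_n(\C)$-orbit.

We have $\mathcal U^{++}=\mathcal P$. Indeed, for a given $P$ and a generic $P''\in\mathcal U$, the subspaces $\im P+\im P''$ and $\ker P\cap\ker P''$ are complementary. The second has dimension $n-2r\ge r$. So some $P'\in\mathcal P$ is orthogonal to both $P$ and $P''$.

Let $\{y,y_2,\ldots,y_m\}$ be an admissible frame with $P_y\in\mathcal U^+$. The connected group $G_y(\C)$ is transitive on the members of $\mathcal P$ orthogonal to $P_y$. Hence
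\begin{equation}\label{open}
\mathcal V=\{g\in G_y(\C):gP_{y_i}g^{-1}\in\mathcal U\text{ for }2\le i\le m\}
\end{equation}
is nonempty and Zariski open, and contains some $\gamma\in\Gamma_y$. The frame $\{y,\gamma y_2,\ldots,\gamma y_m\}$ is admissible. So $y$ is in the span of the lines whose projections lie in $\mathcal U$.

Call $y\in\mathcal L$ {\it good} if $P_y\in\mathcal O\cap\mathcal O^+$. Applying the last paragraph twice, we see that the good lines span $\mathcal L$. It remains to show that every good line $y$ is in the span of good lines $y'$ with
\[
\|z(P_{y'})\|<\tfrac23\|z(P_y)\|.
\]

Write $P=P_y$. By \eqref{split}, $\ker P=(1-P)A\oplus(B\cap\ker P)$. We may therefore identify $\ker P$ with $A^{m-1}$ in such a way that $(1-P)a$ becomes $(a,\ldots,a)$ for $a\in A$, and $B\cap\ker P$ becomes the space of tuples with sum zero. Let $P_2,\ldots,P_m$ be the coordinate projections, extended by zero on $\im P$. For $a\in A$ we have
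\[
P_ia\equiv\frac{(1-P)a}{m-1}\equiv-\frac{Pa}{m-1}\pmod B.
\]
Thus $z(P_i)=-z(P)/(m-1)$.

Take an admissible frame $\{y,y_2,\ldots,y_m\}$. Some element of $G_y(k)$ conjugates each $P_{y_i}$ to $P_i$. Since $m\ge3$, the open set
\[
\Omega=\{g\in G_y(k):\|z(gP_{y_i}g^{-1})\|<\tfrac23\|z(P)\|\text{ for }2\le i\le m\}
\]
is nonempty. It is invariant under left multiplication by $M(P)$, because $M(P)$ acts trivially on $A$ and $k^n/B$. Let $\mathcal V$ be the set \eqref{open} for $\mathcal U=\mathcal O$. By Step~2, there is $\gamma\in\Gamma_y\cap\mathcal V\cap\Omega$. The projections $P_{\gamma y_i}$ lie in $\mathcal O$. They also lie in $\mathcal O^+$, since they are orthogonal to $P\in\mathcal O$. So the lines $\gamma y_i$ are good, and $y$ is in their span. This proves Step~3.

\medskip
\noindent{\bf Step 4.} {\it A finite set spans $\mathcal L$.}
\medskip

Let $X$ be the symmetric space of $\SL_n(k)$, viewed as the space of inner products on $k^n$ up to scale. For $x\in\mathcal L$, let $X_x$ be the set of points at which $P_x$ is self-adjoint. This is a totally geodesic submanifold, and an orbit of the centralizer of $P_x$, which is also the centralizer of $s_x$. Since $\Gamma$ is cocompact, the centralizer of $s_x$ in $\Gamma$ acts cocompactly on $X_x$. The element $s_x$ moves the points of $X_x$ by a constant distance that does not depend on $x$, and $s_x$ determines $x$. So a bounded set meets $X_x$ for only finitely many $x\in\mathcal L$.

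Fix $o\in X$, and suppose that no finite set spans $\mathcal L$. By induction on $\dist(o,X_x)$, there are infinitely many $x\in\mathcal L$ that are not in the span of the lines $y$ with $\dist(o,X_y)<\dist(o,X_x)$. Translating by $\Gamma$ and passing to a subsequence, we obtain one line $x$ and points $o_l\in X$ with the following properties:
\begin{enumerate}
\item $x$ is not in the span of $\{y\in\mathcal L:\dist(o_l,X_y)<\dist(o_l,X_x)\}$;
\item the nearest points $p_l\in X_x$ to $o_l$ converge to a point $p$;
\item the segments $[p_l,o_l]$ converge to a geodesic ray, which is normal to $X_x$ at $p$.
\end{enumerate}
Let $b$ be the Busemann function of this ray, with $b(p)=0$ and $b$ decreasing along the ray. The triangle inequality gives
\[
\limsup_l\bigl(\dist(o_l,w)-\dist(o_l,p_l)\bigr)\le b(w)\qquad(w\in X).
\]
Each element of a span lies in the span of a finite subset. To contradict (1), it therefore suffices to show that $x$ is in the span of the lines $y$ for which $b$ takes a negative value on $X_y$.

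Write the ray as $\exp(tZ)p$, where $Z\ne0$ is traceless and self-adjoint at $p$. Since the ray is normal to $X_x$, the matrix $Z$ maps $\im P_x$ into $\ker P_x$ and $\ker P_x$ into $\im P_x$. By the singular value decomposition, there are orthonormal vectors $f_1,\ldots,f_r\in\im P_x$ and $g_1,\ldots,g_r\in\ker P_x$ such that
\[
Zf_i=\lambda_ig_i,\qquad Zg_i=\lambda_if_i,\qquad\lambda_1\ge\cdots\ge\lambda_r\ge0,
\]
and $Z$ vanishes on their orthogonal complement. Put $a_i^\pm=(f_i\pm g_i)/\sqrt2$. Take an orthonormal basis that begins with $a_1^+,\ldots,a_r^+$ and ends with $a_r^-,\ldots,a_1^-$. In this basis $Z$ is diagonal, with nonincreasing entries. The standard formula for Busemann functions \cite[Chapter~II.10]{BH} gives a constant $c>0$ such that
\begin{equation}\label{busemann}
b(qp)=c\sum_{i=1}^r\lambda_i\bigl(\log|q_{n+1-i,n+1-i}|-\log|q_{ii}|\bigr)
\end{equation}
for every upper triangular $q\in\GL_n(k)$.

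Let $A$ and $B$ be the subspaces generated by the first $r$ and the first $n-r$ basis vectors, and choose $\nu$ with image $A$ and kernel $B$. Since $P_xa_i^+=(a_i^++a_i^-)/2$, the map $2z(P_x)$ is an isometry. By Step~3, $x$ is in the span of the lines $y$ for which $z(P_y)$ is invertible and has operator norm less than $1/2$.

For such a line $y$, use \eqref{split} to define $q\in\GL_n(k)$ as follows. It is the identity on $A$, maps $B\cap\ker P_x$ onto $B\cap\ker P_y$, and sends $P_xa$ to $P_ya$ for $a\in A$. Then $qP_xq^{-1}=P_y$, so $qp\in X_y$. The matrix $q$ preserves $B$, and induces on $k^n/B$ the map $z(P_y)z(P_x)^{-1}$, which has norm less than one. Multiply $q$ on the right by a block diagonal isometry, trivial on $A$, to make it upper triangular. This does not change $qp$. Now the first $r$ diagonal entries are $1$, and the last $r$ have absolute value less than $1$. Since $\lambda_1>0$, formula \eqref{busemann} gives $b(qp)<0$. This is the required contradiction.
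\end{proof}

\section{Several noncompact factors}

The argument applies to products in which no noncompact factor is a group $\SU(p,q)$. We write $\mathbb H$ for Hamilton's quaternions.

\begin{theorem}\label{products}
Let $G=\SU(V,h)$ be $K$-anisotropic, with $m\ge3$ and $n\ge7$. Let $\Sigma$ be the set of archimedean places of $K$ that split in $L$, so that $G(K_v)$ is $\SL_n(\R)$, $\SL_n(\C)$ or $\SL_{n/2}(\mathbb H)$ for $v\in\Sigma$. Suppose that $\Sigma$ is nonempty and that $G$ is compact at the other archimedean places. Then the conclusion of Theorem~\ref{rank} holds, and $C(G)$ is finite.
\end{theorem}

\begin{proof}
Section~\ref{mainproof} and the appendix apply without change, so only Lemma~\ref{frame} has to be checked. For $v\in\Sigma$, choose an embedding $L\to K_v$. Then $\mathcal R\otimes_LK_v$ is a matrix algebra over $\R$, $\C$ or $\mathbb H$. Fix in it an element $\nu_v$ of square zero whose rank in $M_n(\C)$ is $r$, and define $z_v$ as before. The decomposition \eqref{split} and the linear algebra in Steps~3 and~4 are valid over $\mathbb H$, with $r$ and $n$ halved.

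Choose $v_0\in\Sigma$, and carry out Step~1 at $v_0$. For another $v\in\Sigma$, some automorphism of $\C$ carries the chosen embedding of $L$ at $v$ to the one at $v_0$. It extends to a semilinear isomorphism between the two complexifications of $\mathcal R$ that is the identity on $\mathcal R$. The map $z_v(P_y)$ is invertible exactly when $\nu_vP_y\nu_v$ has rank $r$. Under this isomorphism, that becomes a nonempty Zariski open condition on $P_y\in\mathcal P$. Shrink $\mathcal O$ so that these conditions hold for all $v\in\Sigma$.

In Step~2, use the group $\prod_{v\in\Sigma}G_y(K_v)$, with $M(P_y)$ in the factor at $v_0$. In the quaternionic case $n-2r\ge4$, so $M(P_y)$ is still generated by unipotent one-parameter subgroups. The same argument, applied to the largest $K_{v_0}$-subspace of $\Lie H\cap\Lie G_y(K_{v_0})$, shows that $H$ contains $G_y(K_{v_0})$. Since $\Lambda$ is an irreducible lattice, the closed set $H\Lambda$ is the whole product.

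In Step~3, replace $\|z\|$ by $\max_v\|z_v\|$, and construct $P_2,\ldots,P_m$ at each place separately. In Step~4, the space $X$ is a product and $Z=(Z_v)$. Choose $\nu_v$ from the singular value decomposition of $Z_v$. The Busemann function is a sum of expressions \eqref{busemann}, one for each $v$. For the matrices $q$ constructed there, all these expressions are nonpositive, and those with $Z_v\ne0$ are negative. We reach the same contradiction.
\end{proof}

\begin{remark}
We do not obtain Conjecture~\ref{serre} for all groups of type $A$. If $m\le2$, a line belongs to only one frame, and the method gives nothing. The bound $n\ge7$ is used to ensure that $n-2r\ge3$, which excludes symplectic subalgebras in Step~1. For lattices in $\SU(p,q)$, the unit $u$ does not exist.
\end{remark}

\appendix
\section*{Appendix: Subgroups of finite index in $G(K)$}
\setcounter{section}{1}\setcounter{theorem}{0}

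We use two results from \cite[Chapter~9]{PlR2}. The first, due to Margulis, says that every noncentral normal subgroup of $G(K)$ has finite index. The second concerns a nondegenerate hermitian form in at least three variables over a quadratic extension of a number field. It says that the group of rational points of its special unitary group has no proper noncentral normal subgroup. We also use the Hasse principle: a hermitian form over $D$ that is isotropic at every place of $K$ is isotropic \cite[Chapter~10, \S6]{Sch}, \cite{Ha}.

\begin{lemma}\label{smallest}
Let $G$ be as in Theorem~\ref{main} or Theorem~\ref{products}. Then $G(K)$ has a smallest subgroup of finite index, and this subgroup is perfect.
\end{lemma}

\begin{proof}
Choose $0\ne f_1\in V$, and put $c=h(f_1,f_1)$. Replacing $h$ by $c^{-1}h$ and conjugating the involution by $c$ does not change $G$. So we may assume that $h(f_1,f_1)=1$.

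Consider the orthogonal sum $h'$ of $h|_{f_1^\perp}$ and $\langle-1\rangle$. At a place that splits in $L$, a form of rank at least two is automatically isotropic. At any other place, $D$ splits and $h'$ corresponds to an ordinary hermitian form in $n$ variables. Isotropy then means that its Witt index is at least $r$. At a finite place the Witt index is at least $(n-2)/2\ge r$. At a real place $h$ is definite, so $h'$ has signature $(n-r,r)$ up to order. Thus $h'$ is isotropic. Since $h$ is anisotropic, it follows that $h(f_2,f_2)=1$ for some $f_2\in f_1^\perp$.

Choose $f_3\ne0$ orthogonal to $f_1$ and $f_2$, and put $b=h(f_3,f_3)$. The subfield $L'=L(b)$ of $D$ is stable under the involution, which acts nontrivially on it. The special unitary group of the form $\langle1,1,b\rangle$ over $L'$ embeds in $G(K)$. It is infinite and has no proper subgroup of finite index, by the second result above. So it lies in the intersection $G_0$ of all subgroups of finite index in $G(K)$.

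Thus $G_0$ and $[G_0,G_0]$ are noncentral normal subgroups of $G(K)$. Both have finite index by the first result, and hence they are equal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} R.~Bieri and R.~Geoghegan, \emph{Connectivity properties of group actions on non-positively curved spaces}, Mem. Amer. Math. Soc. 161 (2003), no.~765.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BFMV} N.~Brody, D.~Fisher, M.~Mj and W.~van Limbeek, \emph{Greenberg--Shalom's commensurator hypothesis and applications}, arXiv:2308.07785.

\bibitem{CRRZ} P.~Corvaja, A.~S.~Rapinchuk, J.~Ren and U.~Zannier, \emph{Non-virtually abelian anisotropic linear groups are not boundedly generated}, Invent. Math. 227 (2022), 1--26.

\bibitem{Da} S.~G.~Dani, \emph{A simple proof of Borel's density theorem}, Math. Z. 174 (1980), 81--94.

\bibitem{DL} W.~Dicks and I.~J.~Leary, \emph{Presentations for subgroups of Artin groups}, Proc. Amer. Math. Soc. 127 (1999), 343--348.

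\bibitem{DDMS} J.~D.~Dixon, M.~P.~F.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{Fu} K.~Fujiwara, \emph{Finite covers of a product of surfaces with bounded rank and arbitrarily large systole}, arXiv:2609.21952.

\bibitem{Ha} G.~Harder, \emph{Bericht \"uber neuere Resultate der Galoiskohomologie halbeinfacher Gruppen}, Jber. Deutsch. Math.-Verein. 70 (1968), 182--216.

\bibitem{Kn} M.~Kneser, \emph{Normalteiler ganzzahliger Spingruppen}, J. Reine Angew. Math. 311/312 (1979), 191--214.

\bibitem{La} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

\bibitem{Lu} A.~Lubotzky, \emph{Subgroup growth and congruence subgroups}, Invent. Math. 119 (1995), 267--295.

\bibitem{Ma} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{OAI} OpenAI, \emph{The Margulis--Platonov conjecture over number fields}, preprint, September 2026, \texttt{github.com/openai/math}.

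\bibitem{PlR1} V.~P.~Platonov and A.~S.~Rapinchuk, \emph{Abstract properties of $S$-arithmetic groups and the congruence problem}, Russian Acad. Sci. Izv. Math. 40 (1993), 455--476.

\bibitem{PlR2} V.~P.~Platonov and A.~S.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{PrR1} G.~Prasad and A.~S.~Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES 84 (1996), 91--187.

\bibitem{PrR2} G.~Prasad and A.~S.~Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre}, arXiv:0809.1622.

\bibitem{Rag} M.~S.~Raghunathan, \emph{On the congruence subgroup problem}, Publ. Math. IH\'ES 46 (1976), 107--161; \emph{II}, Invent. Math. 85 (1986), 73--117.

\bibitem{Ra1} A.~S.~Rapinchuk, \emph{The congruence subgroup problem}, Contemp. Math. 243 (1999), 175--188.

\bibitem{Ra2} A.~S.~Rapinchuk, \emph{The congruence subgroup property for $S$-arithmetic subgroups of simple algebraic groups when $S$ has positive Dirichlet density}, arXiv:2603.27472.

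\bibitem{Rat} M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991), 235--280.

\bibitem{Sch} W.~Scharlau, \emph{Quadratic and Hermitian forms}, Springer, 1985.

\bibitem{Se} J.-P.~Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. 92 (1970), 489--527.

\bibitem{SV} R.~Sharma and T.~N.~Venkataramana, \emph{Generators for arithmetic groups}, arXiv:math/0409345; Geom. Dedicata 114 (2005), 103--146.

\bibitem{St} R.~Steinberg, \emph{Generators, relations and coverings of algebraic groups, II}, J. Algebra 71 (1981), 527--543.

\bibitem{To} G.~Tomanov, \emph{On the congruence-subgroup problem for some anisotropic algebraic groups over number fields}, J. Reine Angew. Math. 402 (1989), 138--152.

\end{thebibliography}

\end{document}
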